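\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\bar\xi}

\begin{document}

\title{The Computational Cost of Minimax Estimation\\ for Doubly Permuted Monotone Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the estimation of a bounded $n\times n$ matrix that is monotone along its rows and columns after two unknown permutations. This model is a nonparametric version of the permuted linear growth model for bacterial replication, and it contains the strongly stochastically transitive model for pairwise comparisons. The minimax squared Frobenius risk is of order $n$ up to logarithmic factors, but the estimators known to attain it search over all permutations. We construct an estimator that attains this rate in time $n^{O(1)}\exp(n^{1/6})$. It repeatedly splits groups of rows and columns along directions found by searching a spectral subspace of dimension below $n^{1/6}$. We then show that the exponent $1/6$ is sharp in the low-degree polynomial framework: for every $\gamma<1/6$, all estimators of degree $n^{\gamma}$ miss the minimax rate by a power of $n$. Both results hold for Gaussian noise and for Poissonized binary observations.
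\end{abstract}

\section{Introduction}

Read coverage in a growing bacterial population increases from the replication terminus to the origin. When a genome is available only as unordered contigs, the log-coverages therefore form a noisy matrix with monotone rows and permuted columns. Ma, Cai and Li (2021a,b) obtained optimal spectral procedures for this model when the centred signal is nearly of rank one, and left higher ranks open. In their linear growth model, the log-coverage of contig $j$ in sample $i$, measured from the trough, is $a_i(\eta_j-\eta_1)$. This quantity is monotone in the position $\eta_j$ and in the growth rate $a_i\ge0$, and neither order is observed.

We keep these two monotonicity properties and drop the rank assumption. Let $\cM_{n,p}$ be the set of matrices $\Theta\in[0,1]^{n\times p}$ whose rows and columns can be ordered so that the entries are nondecreasing in both directions. We estimate $\Theta$ in squared Frobenius norm under either of two observation models.
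\begin{itemize}
\item[(G)] We observe $Y=\Theta+Z$, where $Z$ has independent $N(0,\sigma^2)$ entries and $\sigma>0$ is a known constant.
\item[(B)] Independently for each $(i,j)$, a Poisson$(1)$ number of Bernoulli$(\Theta_{ij})$ trials is performed, and $Y$ records the numbers of successes and failures.
\end{itemize}
The class $\cM_{n,p}$ is also the standard nonparametric model for crowdsourcing and tournaments, where (B) is the usual sampling scheme.

The minimax risk is of order $n\vee p$ up to logarithmic factors (Shah et al., 2017; Mao et al., 2020). It is attained by least squares over all pairs of permutations. For $n=p$, the risk achieved in polynomial time has been reduced, up to subpolynomial factors, from $n^{7/4}$ (Chatterjee, 2015) to $n^{3/2}$ (Shah et al., 2017), $n^{5/4}$ (Mao et al., 2020) and $n^{7/6}$ (Liu and Moitra, 2020; Pilliat et al., 2024). Efficient minimax procedures exist when one permutation is known (Liu and Moitra, 2020; Pilliat et al., 2023), when only one direction is monotone (Pilliat et al., 2024), and when $\Theta$ takes a bounded number of values (Graf et al., 2024). For $\cM_{n,n}$ itself a gap between statistical and computational rates has been conjectured; see the survey of Carpentier and Verzelen (2025). We know of no published estimator that attains the minimax rate in subexponential time.

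This paper asks how much computation the minimax rate requires. Theorem~\ref{upper} shows that time $n^{O(1)}\exp(n^{1/6})$ is enough. Theorem~\ref{lower} shows that polynomials of degree $n^{\gamma}$ are not enough for any $\gamma<1/6$. Degree $n^\gamma$ is the usual proxy for running time $\exp(n^{\gamma+o(1)})$ (Hopkins, 2018; Ding et al., 2024; Sohn and Wein, 2025), so the two exponents match. Both theorems are unconditional. The correspondence between degree and time is a conjecture, and we use it only to interpret them.

Throughout, $N=n\vee p$ and $L=\log N$, and we assume that $N$ is large. We write $\Theta_i$ for the $i$th row of $\Theta$, $\one$ for a vector of ones, $v_+$ for the coordinatewise positive part of $v$, and $\sigma_k(A)$ for the $k$th singular value of $A$. The norm $\|\cdot\|$ is the Euclidean or the operator norm. A number is \emph{dyadic} if it is an integer power of two. The constants $c,C>0$ may depend on $\sigma$ and may change from line to line. Running times count arithmetic operations, with an eigendecomposition treated as a polynomial-time step.

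\section{Estimation via Spectral Search}

\subsection{Ordered Partitions and the Search for a Direction}\label{search}

Fix orders of the rows and columns in which $\Theta$ is nondecreasing, and call them the true orders. The algorithm maintains a set of surviving rows with an ordered partition $\cP$, and a set of surviving columns with an ordered partition $\cQ$. The partitions are \emph{valid} if their groups are consecutive intervals of the survivors in the true orders. For any nonnegative vector $w$, the score $\langle w,\Theta_i\rangle$ is nondecreasing in the true order, so it can be used to split a group of rows. The difficulty is to find an informative $w$.

We first turn the data into $T_0=\lceil L^{12}\rceil$ independent \emph{copies}. Each copy has mean $\Theta$ and independent sub-Gaussian entries with parameter at most $CT_0$. Under (G), the copies are $Y+\sigma T_0^{1/2}(Z_t-\bar Z)$, where $Z_1,\dots,Z_{T_0}$ are independent standard Gaussian matrices with average $\bar Z$. Under (B), assign the trials at random to $T_0$ folds. In each fold and cell, record a randomly chosen outcome divided by $1-e^{-1/T_0}$, or zero if the cell is empty. Set
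\[
\tau=L^{13},\qquad \Gamma=L^{27},\qquad k=\lfloor N^{1/6}/L\rfloor .
\]

The search takes a group $P\in\cP$ and dyadic parameters $\ell\in[1,2N]$ and $a,h\in[N^{-3},1]$. It uses four fresh copies.

\paragraph{Step 1: dimension reduction.}
Lay out the $p'$ surviving columns on $(0,p']$, so that each $Q\in\cQ$ occupies an interval of length $|Q|$. On this interval, let $f$ equal the mean of $\Theta$ over $P\times Q$. Put $f=-1$ on $(-\infty,0]$ and $f=2$ on $(p',\infty)$. For integers $t$, define the windows $W_t=((t-1)\ell,t\ell]$ and the jumps
\[
J_t=\frac1\ell\int_{W_{t+3}}f-\frac1\ell\int_{W_{t-3}}f .
\]
Estimate $J_t$ by plugging in the first copy. Retain the windows that meet $(0,p']$ and whose estimated jump is at least $3h/8$, and let $D$ be their number. For a retained $t$, let $S_t$ be the union of the groups $Q$ with $|Q|\le\ell$ whose right endpoint lies in $W_t$. These sets are disjoint and have size at most $2\ell$. Let $E$ be the matrix with the $D$ columns $(2\ell)^{-1/2}\one_{S_t}$, so that $E\ge0$ and $\|E\|\le1$.

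\paragraph{Step 2: spectral step.}
Let $\bar A$ be the matrix with rows $\Theta_iE$, $i\in P$, centred by subtracting the average row. Let $\bar A'$ and $\bar A''$ be the same matrix computed from the second and third copies. Let $\widehat G$ be the symmetric part of $\bar A'^\top\bar A''$, and let $\cV\subset\R^D$ be the span of the eigenvectors for its $k'=k\wedge D$ largest eigenvalues.

\paragraph{Step 3: search.}
The candidates are the vectors $w=Ev_+$, where $v\in\cV$ has norm at most one and its coordinates in the eigenbasis are multiples of $1/(4\surd k')$. There are at most $N^{k'}$ of them. Put $q=\lfloor a|P|/16\rfloor$ and $q'=\lfloor|P|/16\rfloor$. For each candidate, compute the scores of the rows of $P$ from the fourth copy. Return the candidate that maximizes the $q$th largest score minus the $q'$th smallest score. If $D=0$ or $q=0$, return nothing.

\subsection{The Proposed Estimator}

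The \emph{reflection} of $\Theta$ is obtained by replacing each entry $x$ by $1-x$ and reversing both orders. The four \emph{versions} of $\Theta$ are $\Theta$, its transpose and their reflections.

In one \emph{round}, we run the search for all four versions, all groups and all parameter values. This gives $O(L^3)$ nonnegative directions for each group of rows or columns. For each direction, we compute the scores of the members of the group from a fifth fresh copy, and we draw a uniformly shifted grid of spacing $\Gamma$. A member is discarded if one of its scores is within $\tau$ of the corresponding grid. The remaining members are grouped by their vectors of grid cells, and the new groups are ordered by the sum of the cell indices.

A \emph{run} starts from the trivial partitions and performs $\lceil L^{10}\rceil$ rounds. It then arranges a fresh copy of the surviving submatrix in the order of the groups, pads it with ones to a square of dyadic side less than $2N$, and soft-thresholds its two-dimensional Haar coefficients at level $\tau$. We perform $\lceil10L\rceil$ runs. The estimate $\widehat\Theta_{ij}$ is taken from the first run in which both $i$ and $j$ survive, and is clipped to $[0,1]$. It is zero if there is no such run.

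Hierarchical sorting by weighted sums, with weights found by change-point detection and a spectral step, is due to Liu and Moitra (2020) and Pilliat et al.\ (2023, 2024). Enumeration of a leading eigenspace is familiar from Arora et al.\ (2015), and random padded partitions go back to Bartal (1996). The main new point is that, when both directions are monotone, an eigenspace of dimension $k$ always suffices.

\section{Theoretical Properties}

\subsection{Risk Upper Bound}

\begin{theorem}[Uniform Upper Bound]\label{upper}
Under (G) or (B), the estimator $\widehat\Theta$ can be computed in time $N^{C}\exp(N^{1/6})$ and satisfies
\[
\sup_{\Theta\in\cM_{n,p}}\E\|\widehat\Theta-\Theta\|_F^2\le N(\log N)^C .
\]
\end{theorem}

This is the minimax rate up to logarithmic factors, with no condition on rank, smoothness or separation.

The following heuristic, which is not part of the proof, explains the exponent. Split the rows and the columns of an $n\times n$ matrix into $K$ groups, and let the matrix rise by order $1/K$ from one group to the next. Declare a fraction $a$ of each group exceptional. In a hidden set of blocks, raise by order $1/K$ the entries that join two exceptional indices. Missing these entries costs about $n^2a^2/K^2$, which exceeds $n$ once $a$ exceeds $K/\surd n$. Near this threshold, row sums do not reveal the exceptional rows. They can be found once the hidden blocks, which define a direction in $\R^K$, are known.

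This direction contributes a variance of order $a$ to the normalized block sums of the rows. Monotonicity forces the $j$th eigenvalue of their covariance to decay like $j^{-2}$, so the direction lies near the span of the leading $a^{-1/2}$ eigenvectors. The dimension to be searched is therefore $K\wedge(n^{1/4}K^{-1/2})$, which is at most $n^{1/6}$.

\subsection{Optimality of the Exponent}

An estimator has \emph{degree at most $D$} if each of its entries is a polynomial of degree at most $D$ in the entries of $Y$ (Schramm and Wein, 2022).

\begin{theorem}[Low-Degree Lower Bound]\label{lower}
Fix $0<\delta<1/1350$. There is $c>0$ such that, for all large $n$, some prior on $\cM_{n,n}\cap[1/2,3/4]^{n\times n}$ has the following property. Under (G) or (B), every estimator $\widetilde\Theta$ of degree at most $n^{1/6-225\delta}$ has Bayes risk
\[
\E\|\widetilde\Theta-\Theta\|_F^2\ge c\,n^{1+\delta}.
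\]
\end{theorem}

The prior is the configuration just described, with $K$ slightly below $n^{1/6}$. Its groups are known, so the bound is not caused by any difficulty that polynomials have in sorting coarsely. The ordinary rows and columns follow a monotone path that cancels the leading effects of the hidden blocks on the low-order moments. Hiding a direction by moment matching is a standard device (Diakonikolas et al., 2017). Here it must be done monotonically, on both sides of the matrix, and with only a factor $n^{O(\delta)}$ to spare. The proof extends the dual certificate that Sohn and Wein (2025) built for the planted submatrix model.

\section{A Special Case: Stochastically Transitive Tournaments}

Let $\Theta_{ij}=1-\Theta_{ji}$ be the probability that player $i$ beats player $j$. The matrix is \emph{strongly stochastically transitive} if the $n$ players can be ranked so that $\Theta_i\ge\Theta_j$ coordinatewise whenever $i$ is ranked above $j$. Suppose that each pair plays an independent Poisson$(2)$ number of games. Orienting each game at random and simulating the diagonal gives model (B).

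\begin{corollary}\label{sst}
Over strongly stochastically transitive matrices, risk $n(\log n)^C$ is attained in time $n^C\exp(n^{1/6})$. For every $\gamma<1/6$ there is $\delta>0$ such that, for large $n$, every estimator of degree at most $n^\gamma$ has maximum risk at least $n^{1+\delta}$.
\end{corollary}

\section{Discussion}\label{discussion}

Theorems~\ref{upper} and~\ref{lower} concern the cost of reaching the minimax rate. They do not identify the best risk achievable in polynomial time, and we have not optimized the constant $225$. Theorem~\ref{lower} covers polynomial estimators only, and a reduction from a standard hardness assumption remains open. The estimator of Theorem~\ref{upper} is not itself a polynomial, and its logarithmic factors are far too large for practical use. For binary data, it also relies on Poissonization to produce independent copies.

\section*{References}
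\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Arora, S., Barak, B. and Steurer, D. (2015). Subexponential algorithms for unique games and related problems. \emph{J. ACM} 62.
\item Bartal, Y. (1996). Probabilistic approximation of metric spaces and its algorithmic applications. \emph{FOCS}.
\item Carpentier, A. and Verzelen, N. (2025). Statistical and computational challenges in ranking. arXiv:2512.21111.
\item Chatterjee, S. (2015). Matrix estimation by universal singular value thresholding. \emph{Ann. Statist.} 43.
\item Diakonikolas, I., Kane, D. and Stewart, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}.
\item Ding, Y., Kunisky, D., Wein, A. and Bandeira, A. (2024). Subexponential-time algorithms for sparse PCA. \emph{Found. Comput. Math.} 24.
\item Graf, M., Carpentier, A. and Verzelen, N. (2024). Optimal level set estimation for non-parametric tournament and crowdsourcing problems. arXiv:2408.15356.
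\item Hopkins, S. (2018). \emph{Statistical Inference and the Sum of Squares Method}. PhD thesis, Cornell University.
\item Liu, A. and Moitra, A. (2020). Better algorithms for estimating non-parametric models in crowd-sourcing and rank aggregation. \emph{COLT}.
\item Ma, R., Cai, T. T. and Li, H. (2021a). Optimal estimation of bacterial growth rates based on a permuted monotone matrix. \emph{Biometrika} 108.
\item Ma, R., Cai, T. T. and Li, H. (2021b). Optimal permutation recovery in permuted monotone matrix model. \emph{J. Amer. Statist. Assoc.} 116.
\item Mao, C., Pananjady, A. and Wainwright, M. (2020). Towards optimal estimation of bivariate isotonic matrices with unknown permutations. \emph{Ann. Statist.} 48.
\item Pilliat, E., Carpentier, A. and Verzelen, N. (2023). Optimal permutation estimation in crowd-sourcing problems. \emph{Ann. Statist.} 51.
\item Pilliat, E., Carpentier, A. and Verzelen, N. (2024). Optimal rates for ranking a permuted isotonic matrix in polynomial time. \emph{SODA}.
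\item Schramm, T. and Wein, A. (2022). Computational barriers to estimation from low-degree polynomials. \emph{Ann. Statist.} 50.
\item Shah, N., Balakrishnan, S., Guntuboyina, A. and Wainwright, M. (2017). Stochastically transitive models for pairwise comparisons: statistical and computational issues. \emph{IEEE Trans. Inform. Theory} 63.
\item Sohn, Y. and Wein, A. (2025). Sharp phase transitions in estimation with low-degree polynomials. arXiv:2502.14407.
\end{list}
\normalsize

\newpage
\begin{center}\Large Supplementary Material\end{center}
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}

\section{Risk Upper Bound: Proof of Theorem \ref{upper}}

The running time follows from $N^k\le\exp(N^{1/6})$. To bound the risk, let $H=L^{A}$, where $A$ is a sufficiently large constant that is used only in the analysis. In this section, $x\lesssim y$ means $x\le L^Cy$ with $C$ not depending on $A$.

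\subsection{Preliminaries}

Each copy is independent of everything computed before it is used. With probability $1-e^{-cL^2}$, the following statements hold in every round of every run.
\begin{enumerate}
\item[(E1)] Each linear statistic used in Step 1, in splitting or in thresholding has error at most $\tau$ times the norm of its coefficients.
\item[(E2)] In Step 2, $\|\widehat G-\bar A^\top\bar A\|\lesssim(\|\bar A\|_F+|P|^{1/2}+D^{1/2})D^{1/2}$.
\item[(E3)] In Step 3, if $q\ge D$, then for every candidate fewer than $q/2$ rows have a score error exceeding $\tau$.
\end{enumerate}
Statement (E1) is a union bound over polynomially many sub-Gaussian variables. For (E2), expand the product, condition on the second copy, and take a union bound over $1/4$-nets of the unit spheres. For (E3), the failure probability in one search is at most $N^{D}(2Ne^{-cL^2})^{q/2}$. We work on this event.

By (E1), the observed and true scores of a survivor lie in the same grid cell. True scores are monotone, so the partitions remain valid.

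Let $\Phi$ be the sum of the squared deviations of the surviving entries from their block means. It does not increase from one round to the next. For $P\in\cP$, let $V(P)=\sum_{i\in P}\|\Theta_i-\bar\Theta_P\|^2$, where $\bar\Theta_P$ is the average row and the norm is over the surviving columns. Define $V(Q)$ in the same way, and put
\[
\Psi=\sum_{P}V(P)\log(2|P|)+\sum_QV(Q)\log(2|Q|).
\]
The sums $\sum_PV(P)$ and $\sum_QV(Q)$ are each at most $\Phi$, and together they are at least $\Phi$. Hence $c\Phi\le\Psi\le CL\Phi$. The key step is the following.

\begin{proposition}\label{round}
If $\Phi\ge NHL^8$ at the start of a round, then the round multiplies $\Psi$ by at most $1-c/L^8$.
\end{proposition}

Its proof uses two deterministic lemmas, which are proved in Section~\ref{technical}. Consider a nondecreasing block with $m$ rows and $m'$ columns, and an interval $I\subset(0,1]$. We say that the block has an \emph{$(a,I,h)$-step} if, in every column $\lceil ym'\rceil$ with $y\in I$, each of the top $\lceil am\rceil$ entries exceeds each of the bottom $\lceil m/4\rceil$ entries by at least $h$. We call these the \emph{step columns}.

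\begin{lemma}\label{step}
Let a nondecreasing block have at most $N$ rows and columns, and entries in $[0,1]$ with variance $v\ge N^{-2}$. Then one of its four versions has an $(a,I,h)$-step such that $a$, $h$ and $b=|I|$ are dyadic, $I$ is $(1/4,1/2]$ or $(1-2b,1-b]$, and
\[
a\le\min(1/2,2b),\qquad abh^2\ge cv/L^2 .
\]
\end{lemma}

\begin{lemma}\label{decay}
If $\bar A$ has $m$ rows and nondecreasing columns, then $\sigma_{k+1}^2(\bar A)\le C\log^2(2m)\|\bar A\|_F^2/k^2$ for all $k\ge1$.
\end{lemma}

\subsection{Proof of Proposition \ref{round}}

\paragraph{A homogeneous family of blocks.}
Blocks of variance below $N^{-2}$ contribute at most one to $\Phi$. Apply Lemma~\ref{step} to the others, and classify them by the version, the triple $(a,I,h)$ and the dyadic sizes of their sides. Since $a,b,h\ge N^{-3}$, there are $O(L^5)$ classes. After passing to a version of $\Theta$, we obtain a family of \emph{active} blocks $P\times Q$. They all have an $(a,I,h)$-step and satisfy $m_1\le|P|<2m_1$ and $m_2\le|Q|<2m_2$, with $m_1,m_2$ dyadic. If $s_P$ is the number of active blocks in the row group $P$, then
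\[
\mu_P=s_P\,abh^2m_1m_2\quad\text{satisfies}\quad \sum_P\mu_P\ge c\Phi/L^7\ge4NH .
\]

A column increases by at most one in total, and all active blocks in a given $Q$ have the same step columns. Each $Q$ therefore contains at most $1/h$ active blocks, and $\sum_P\mu_P\le Nabhm_1$. It follows that
\begin{equation}\label{tv}
abhm_1\ge H .
\end{equation}
Call $P$ \emph{good} if $\mu_P\ge Hm_1$ and $\mu_P\ge V(P)/L^8$. The groups that fail either condition carry at most a quarter of $\sum_P\mu_P$, so the good groups carry at least half. Fix a good $P$, and write $s=s_P$ and $\mu=\mu_P$.

\paragraph{Choice of the scale.}
Call a window \emph{steep} if $J_t\ge h/2$. Since $f$ is nondecreasing with range in $[-1,2]$, we have $\sum_tJ_t\le18$. Hence at most $36/h$ windows at a given scale are steep.

Let $\ell\ge2m_2$, and suppose that a window $W_t$ is not steep and contains the right endpoint of an active $Q$. Then $f$ varies by less than $h/2$ on $W_{t-2}\cup\dots\cup W_{t+2}$, so these windows lie in $(0,p']$. Let $\Theta'(i,x)$ be the mean of row $i$ over the column group at position $x$. By a step column of $Q$, there is a number $z$ with the following two properties. The top $\lceil a|P|\rceil$ rows have $\Theta'\ge z+h/2$ on $W_{t+2}$, and the bottom quarter of the rows have $\Theta'\le z-h/2$ on $W_{t-2}$. On these five windows, either $f\le z+h/4$ throughout or $f\ge z-h/4$ throughout. In both cases,
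\[
\sum_{i\in P}\int_{W_{t-2}\cup W_{t+2}}\{\Theta'(i,x)-f(x)\}^2dx\ge am_1\ell h^2/32 .
\]
The same sum with the integral taken over $(0,p']$ is at most $V(P)$, by Jensen's inequality. The number of such windows is therefore at most
\begin{equation}\label{flat}
64V(P)/(am_1\ell h^2)\lesssim sm_2/\ell .
\end{equation}

For each active $Q$, take the smallest dyadic scale $\ell\ge2m_2$ at which the window containing its right endpoint is steep. This scale is at most $2N$, because $J_1=3$ when $\ell\ge p'$. Some scale $\ell$ is shared by at least $cs/L$ active groups. Fix this scale, and let $\cW$ be the set of their windows.

If $\ell=2m_2$, then $|\cW|\le s$. Otherwise, each window in $\cW$ has a half that is counted by (\ref{flat}) at scale $\ell/2$. Moreover, the $cs/L$ groups lie in the sets $S_t$ with $t\in\cW$. Hence
\begin{equation}\label{windows}
|\cW|\ell\lesssim sm_2\lesssim|\cW|\ell\le36\ell/h .
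\end{equation}
Since $H\le\mu/m_1=sabh^2m_2$ and $a\le2b$, we also obtain
\begin{equation}\label{second}
H\lesssim b^2h\ell .
\end{equation}

\paragraph{The dimension.}
Consider the search with parameters $(\ell,a,h)$. By (E1), (\ref{tv}) and (\ref{second}), the jumps are estimated to within $2\tau(m_1\ell)^{-1/2}\le h/8$. All windows in $\cW$ are therefore retained, and every retained window has $J_t\ge h/4$. Thus $D\le72/h$, and also $D\le3N/\ell$. Together with (\ref{tv}) and (\ref{second}), these bounds give
\begin{equation}\label{dim}
q\ge D,\qquad D\lesssim b^2m_1/H,\qquad D^2b^{-2}\lesssim N/H .
\end{equation}

\paragraph{The signal.}
Let $\Delta\in\R^D$ be the average of the rows of $\bar A$ ranked $2q+1,\dots,3q$ from the top, minus the average of those ranked $2q'+1,\dots,3q'$ from the bottom. Then $\Delta\ge0$, and $\Delta=\bar A^\top\zeta$ for a vector with $\|\zeta\|^2\le2/q$. Each active group has at least $bm_2$ step columns, so $\sum_{t\in\cW}\Delta_t\gtrsim sbm_2h\ell^{-1/2}$. By the Cauchy--Schwarz inequality and (\ref{windows}),
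\begin{equation}\label{signal}
\|\Delta\|^2\gtrsim sm_2b^2h^2=\frac{b\mu}{am_1}\ge H/2,\qquad q\|\Delta\|^2\gtrsim b\mu .
\end{equation}

We claim that the component of $\Delta$ orthogonal to $\cV$ has norm at most $\|\Delta\|/4$. This is trivial if $D\le k$, so suppose that $D>k$. Then (\ref{dim}) and $k^6\gtrsim N$ give $k^4b^2\ge k^6b^2/D^2\gtrsim H$. Since $\|\bar A\|_F^2\le V(P)\lesssim\mu$, Lemma~\ref{decay} yields
\[
\sigma_{k+1}^2(\bar A)\lesssim\mu/k^2\lesssim b\mu H^{-1/2}.
\]
By (E2), (\ref{dim}) and $m_1\le\mu/H$, we also have $\|\widehat G-\bar A^\top\bar A\|\lesssim b\mu/H$. Weyl's inequality now shows that every unit vector $v\perp\cV$ satisfies
\[
\langle v,\Delta\rangle^2\le\frac2q\|\bar Av\|^2\le\frac2q\big\{\sigma_{k+1}^2(\bar A)+2\|\widehat G-\bar A^\top\bar A\|\big\}\lesssim H^{-1/2}\|\Delta\|^2 .
\]
This proves the claim when $A$ is large.

Normalize the projection of $\Delta$ onto $\cV$ and round its coordinates towards zero. This gives a grid vector $v$ with $\langle v_+,\Delta\rangle\ge\langle v,\Delta\rangle\ge\|\Delta\|/2$. For the candidate $Ev_+$, the true scores of the top $2q$ rows exceed those of the bottom $2q'$ rows by at least $\|\Delta\|/2$. By (E3), the criterion in Step 3 is at least $\|\Delta\|/2-2\tau$ at this candidate, and hence at the returned one.

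Apply (E3) to the returned candidate and use the monotonicity of its true scores. The top $\lceil q/2\rceil$ rows then exceed the bottom $\lceil q'/2\rceil$ rows in true score by at least $\|\Delta\|/2-4\tau$. By (\ref{signal}), this is larger than $\Gamma$.

\paragraph{The decrease of the potential.}
Let $U$ be the set of the top $\lceil q/2\rceil$ rows of $P$. No new group contains both a row of $U$ and one of the bottom $\lceil q'/2\rceil\ge|P|/40$ rows. Each row of $U$ is therefore discarded or placed in a group of size at most $39|P|/40$. Recentring the new groups and deleting columns can only lower the sums of squares. So no term of $\Psi$ increases when it is replaced by the terms of its new groups, and the term of $P$ decreases by at least
\[
\log(40/39)\sum_{i\in U}\|\Theta_i-\bar\Theta_P\|^2 .
\]
In a step column, at least a quarter of the entries lie $h$ or more below the average over $U$, and the other entries have a mean no larger than that average. The average over $U$ thus exceeds the group mean by at least $h/4$. There are at least $sbm_2$ step columns, so the decrease is at least $cq\,sbm_2h^2\ge c\mu$. Summing over the good groups, $\Psi$ decreases by at least $c\Phi/L^7\ge c\Psi/L^8$. \qed

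\subsection{Completion of the Proof}

Initially $\Psi\le CN^2L$. By Proposition~\ref{round}, each run ends with $\Phi\le NHL^8$.

Let $M$ be the padded matrix of block means, which is nondecreasing in both directions. A Haar coefficient of $M$ on a square of side $r$ is at most $r$ times the range of $M$ on that square. These ranges sum to at most one along each diagonal of squares, and there are at most $4N/r$ diagonals. The Haar coefficients of $M$ therefore have $\ell_1$ norm at most $CNL$.

By (E1), soft thresholding estimates a true coefficient $x$ with error at most $|x|\wedge2\tau$. The padded signal is at squared distance $\Phi$ from $M$, so the squared error of a run on its surviving entries is at most $2\Phi+C\tau NL$.

Each direction discards a given row or column with probability $2\tau/\Gamma$, whatever the data are. A row or column meets $O(L^{13})$ directions in a run, so each entry survives a run with conditional probability at least $1/2$. It survives no run with probability at most $N^{-6}$. The risk is therefore at most
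\[
\lceil10L\rceil(2NHL^8+C\tau NL)+N^2(N^{-6}+e^{-cL^2})\le NL^C. \qquad\qed
\]

\section{Low-Degree Lower Bound: Proof of Theorem \ref{lower}}

The notation in this section is independent of the previous one. Constants may depend on $\delta$, and $D=\lfloor n^{1/6-225\delta}\rfloor$ is the degree.

\subsection{The Prior}

Put $J=\lceil1/\delta\rceil+3$ and
\begin{gather*}
\beta=n^{-\delta},\quad y=\beta^{-9},\quad \eps=\beta^{17},\quad \theta=y\eps,\quad\vartheta=y\eps^2,\quad\Lambda=3/\eps,\quad\rho=\eps^6,\quad\rho'=\eps^{12},\\
K=\lfloor n^{1/6}\eps^9\rfloor,\quad h=\frac1{50K},\quad a'=\frac{y}{h\surd n},\quad\pi=\frac1{J+9+a'},\quad a=\pi a'.
\end{gather*}
We assume that $n=Km$ for an integer $m$. Otherwise we work on a submatrix of side $K\lfloor n/K\rfloor$ and set the remaining entries equal to $3/4$. For large $n$, we have $y\le1/\eps$ and
\begin{equation}\label{par}
aK^2\le\eps^{26},\qquad\eps^{J-1}\le\surd a,\qquad a^2m\le Cy^2K,\qquad D\le\beta^{70}K .
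\end{equation}

Split the rows and the columns into $K$ fixed groups of size $m$, indexed by $P,Q\in\{1,\dots,K\}$. For each block $(P,Q)$, let $\bx_{PQ}$ independently equal $1-\eps$, $-\eps$ or $0$ with probabilities $\eps/2$, $(1-\eps)/2$ and $1/2$. Put $\xi_{PQ}=\eps+\bx_{PQ}\in[0,1]$. Then $\E\bx_{PQ}=0$, and $\E|\bx_{PQ}|^t\le\eps$ for $t\ge2$.

Rows and columns are called \emph{sites}. For a given site, let $(\bx_1,\dots,\bx_K)$ be the variables of the $K$ blocks that contain it, and put $w=y(\bx_1,\dots,\bx_K)$. Each site independently receives a \emph{type}, which determines two numbers $u,g$ and a vector $R\in\R^K$. The top type has probability $a$, and each of the $J+9$ other types has probability $\pi$. In increasing order, the types are as follows.
\[
\begin{array}{llcc}
\text{type}&R&u&g\\\hline
\text{bottom}&-\vartheta\one&-a'&0\\
\text{off}&0&0&0\\
\text{twin }l=0,\dots,J&(l+1)\vartheta\one+c_l\{(\theta_*+\vartheta)\one+w\}&0&g_l\surd a/\Lambda\\
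\text{shift }l=1,2,3&x_l\one+s_lw&0&0\\
\text{sweep }l=1,2,3&z^{\pm}_{l,k}\pm d_l\bx_kw&0&0\\
\text{top}&\theta_*\one+w&1&0
\end{array}
\]
Here $\theta_*=(J+8)\vartheta+\theta$ and $x_l=(J+1+l)\vartheta$. The numbers $g_l$ are proportional to $(-1)^l\binom Jl$, with $\pi\sum_lg_l^2=1$, and $c_l=\Lambda g_l\surd a$. Thus $\sum_lg_l(l+1)^q=0$ for $0\le q<J$. Each sweep is divided into $2K$ equally likely subtypes $(1,-),(1,+),\dots,(K,-),(K,+)$, in this order. With $x_l'=(J+4+l)\vartheta$ and the standard basis vectors $e_k$,
\[
z^-_{l,k}=x'_l\one+\rho\sum_{k'<k}e_{k'}+\frac{(2k-1)\rho'}K\one,\qquad z^+_{l,k}=z^-_{l,k}+\rho e_k+\frac{\rho'}K\one .
\]

It remains to choose $s_l$ and $d_l$. For $t=1,2$ and $q\ge0$, define
\[
\theta_l=(l+1)\vartheta+c_l(\theta_*+\vartheta),\qquad M_{t,q}=a\theta_*^q+\pi\sum_{l=0}^Jc_l^t\theta_l^q .
\]
Let $s_l$ and $v_l$ solve the Vandermonde systems
\begin{equation}\label{match}
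\pi\sum_{l=1}^3s_lx_l^q=-M_{1,q},\qquad\sum_{l=1}^3v_l(x_l')^q=-M_{2,q}\qquad(q=0,1,2),
\end{equation}
and put $d_l=v_lKy/(\pi\rho)$. For a row $i$ in group $P$ and a column $j$ in group $Q$, set
\begin{equation}\label{prior}
\Theta_{ij}=\frac12+5h(P+Q)+\frac{R_Q(i)+R_P(j)}{\surd n}+h\xi_{PQ}(u_iu_j-g_ig_j).
\end{equation}

The next two lemmas are proved in Section~\ref{technical}. In the second, $k_1,\dots,k_r$ is a list of coordinates, possibly with repetitions. For $A\subset\{1,\dots,r\}$ we write $\bx^A=\prod_{s\in A}\bx_{k_s}$ and $b_A^*=ay^{|A|}\theta^{r-|A|}$.

\begin{lemma}\label{mono}
The matrix (\ref{prior}) belongs to $\cM_{n,n}$ and has entries in $[1/2,3/4]$.
\end{lemma}

\begin{lemma}\label{moments}
Let $\E_0$ denote expectation over the type of one site, given $\xi$. All coefficients below are deterministic.
\begin{enumerate}
\item[(i)] $\E_0u=\E_0g=0$ and $\E_0(uR)=\E_0(gR)$.
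\item[(ii)] If $\phi$ is a nonempty product of factors $u$, $g$ and $1\{\mathrm{top}\}$, then $\E_0(\phi\prod_sR_{k_s})=\sum_Ab_A\bx^A$ with $|b_A|\le C^{r+1}b_A^*$.
\item[(iii)] We have
\[
\E_0\prod_sR_{k_s}=b_\emptyset+\sum_{A\ne\emptyset}\bx^A\Big(b_A+\frac1K\sum_{k=1}^K\sum_{t=1}^rb_{A,k,t}\,\bx_k^{\,t}\Big),
\]
where $|b_A|\le C^rb_A^*$ and $|b_{A,k,t}|\le C^r\eps^2b_A^*$ for $A\neq\emptyset$. If $r\le3$ and $|A|\in\{1,2\}$, then $|b_A|\le C\eps^2b_A^*$.
\end{enumerate}
\end{lemma}

Fix an entry $(i_0,j_0)$, lying in the block $(P_0,Q_0)$, and let
\[
x=\xi_{P_0Q_0}\,1\{i_0\text{ and }j_0\text{ are of the top type}\}.
\]

\begin{proposition}\label{corr}
Every polynomial $f$ of degree at most $D$ satisfies $|\E\{xf(Y)\}|\le Ca^2\{\E f(Y)^2\}^{1/2}$.
\end{proposition}

We first deduce the theorem. Since $\E x^2\ge\eps a^2/2$ and $a^2=o(\eps)$, the proposition gives
\[
\E(f-x)^2\ge\E x^2-Ca^4\ge\eps a^2/4
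\]
for every such $f$. Next, $\Theta_{i_0j_0}$ differs from $\frac12+5h(P_0+Q_0)+hx$ by a term with second moment at most $C/n$. Indeed, the coordinates of $R$ have second moment at most one, $|hg_ig_j|\le n^{-1/2}$, and the terms of $hu_iu_j$ that involve a bottom site have second moment at most $Ch^2a'^3\le1/n$. Every entry of an estimator of degree at most $D$ therefore has mean squared error at least
\[
h^2\eps a^2/8-C/n=\pi^2/(8\beta n)-C/n .
\]
Summing over the entries proves Theorem~\ref{lower}.

\subsection{Proof of Proposition \ref{corr}}

\paragraph{Reduction to derivatives.}
Let $S$ be the vector with the following coordinates. The \emph{legs} are $S_{iQ}=R_Q(i)/\surd K$ and $S_{jP}=R_P(j)/\surd K$, and the \emph{edges} are $S_{ij}=h\xi_{PQ}(u_iu_j-g_ig_j)$. Legs and edges are called \emph{arcs}, and each arc lies over one block. By (\ref{prior}), $\Theta$ is an affine function of $S$ whose linear part has norm at most $\surd3$.

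Given $\Theta$, the observations are independent. They are either Gaussian or Poisson with means at least $1/4$. Let $\nu$ be their mean vector and $F(\nu)=\E(f\mid\nu)$, which is a polynomial of degree at most $D$. Parseval's identity for the Hermite or Charlier polynomials gives
\[
\E(f^2\mid\nu)=\sum_\alpha\frac{(\partial^\alpha F)^2}{\alpha!}\prod_t\mathrm{var}(Y_t\mid\nu)^{\alpha_t}\ge\sum_{d\ge0}\frac{\sigma_0^{2d}}{d!}\|\nabla^dF\|_F^2,\qquad\sigma_0=\sigma\wedge\tfrac12 .
\]
The vector $\nu$ is affine in $S$, with a linear part of norm at most $4$. By the chain rule, the polynomial $G(S)=\E(f\mid S)$ satisfies, with $\sigma_1=\sigma_0/4$,
\begin{equation}\label{fock}
\E(xf)=\E\{xG(S)\},\qquad\E f^2\ge\sum_\alpha\frac{\sigma_1^{2|\alpha|}}{\alpha!}\E\{\partial^\alpha G(S)\}^2 .
\end{equation}

\paragraph{Marked components.}
View a multi-index $\alpha$ as a multigraph with legs on the set of sites, and label its repeated arcs. Add a \emph{root edge} between $i_0$ and $j_0$, which stands for $x$ and is not counted in $|\alpha|$. Given $\xi$, the sites are independent. Hence $\E(xS^\alpha\mid\xi)$ is the product over the connected components $\gamma$ of $F_\gamma=\E(S^\gamma\mid\xi)$, with the factor $x$ included in the root component. A component with a single site is called a \emph{star}.

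Suppose that a non-root component is a tree with at least one edge and at most three arcs. Either some site has one edge and no leg, or the component is a single edge with one leg at each end. In both cases, Lemma~\ref{moments}(i) gives $F_\gamma=0$. We omit these components from now on.

For any other component, write $\xi=\eps+\bx$ on each edge, expand $u_iu_j-g_ig_j$, and apply Lemma~\ref{moments} at each site. This expresses $F_\gamma$ as a sum over \emph{markings}. A marking selects some arcs, and possibly the root edge, each of which contributes the factor $\bx$ of its block. A star may also carry one \emph{free mark}, which contributes the factor $\bx_k^{\,t}$ in Lemma~\ref{moments}(iii). Suppose that $\gamma$ has $v$ sites, $e_1$ edges and $e_2$ legs, and that $e_0$ of its arcs are unmarked. Except for the empty marking of a star, the coefficient of the marking is at most
\begin{equation}\label{coef}
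C^{e_1+e_2+1}\,a^v\,h^{e_1}\,(y/\surd K)^{e_2}\,\eps^{e_0}\,\omega
\end{equation}
in absolute value. Here $\omega=\eps^2/K$ if there is a free mark. Without a free mark, $\omega=\eps^2$ for a star with at most three legs and at most two marks, and $\omega=1$ in all other cases.

\paragraph{The certificate.}
A \emph{cluster} $\cC$ is a family of site-disjoint marked components that contains the root component and is connected, where two components are adjacent if they mark a common block. Let $\alpha_\cC$ be its multigraph. Let $w_\cC$ be the product of its coefficients, multiplied by the expectation of the product of its $\bx$ factors. Consider the event that all sites of $\cC$ are off and that $\bx=0$ on all its marked blocks. Let $\chi_\cC$ be the indicator of this event divided by its probability. We claim that
\begin{equation}\label{cert}
\E\{xG(S)\}=\sum_{\cC:\,|\alpha_\cC|\le D}\frac{w_\cC}{\alpha_\cC!}\,\E\{\chi_\cC\,\partial^{\alpha_\cC}G(S)\}.
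\end{equation}

It suffices to take $G=S^\alpha$. Expand all components of $\alpha$ into markings, and group the terms by the cluster $\cC$ that contains the root. The other components then range over the markings that avoid the blocks marked by $\cC$. Summing over these markings is the same as setting $\bx=0$ on those blocks. By independence, the terms belonging to $\cC$ sum to $w_\cC\E(\chi_\cC S^{\alpha-\alpha_\cC})$.

On the other hand, every arc at an off site vanishes. So $\chi_\cC\partial^{\alpha_\cC}S^\alpha/\alpha_\cC!$ is zero unless the components of $\cC$ are components of $\alpha$, and in that case it equals $\chi_\cC S^{\alpha-\alpha_\cC}$. This proves (\ref{cert}).

Let $\varphi(\cC)$ be the number of free marks. We have $\E\chi_\cC^2\le C^{|\alpha_\cC|+1}$, and the sum of $K^{-\varphi(\cC)}$ over the clusters with a given multigraph $\alpha$ is at most $C^{|\alpha|+1}$. Combining (\ref{fock}) and (\ref{cert}) with two applications of the Cauchy--Schwarz inequality gives
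\begin{equation}\label{sum}
\frac{\{\E(xf)\}^2}{\E f^2}\le\sum_{\cC:\,|\alpha_\cC|\le D}C^{|\alpha_\cC|+1}K^{\varphi(\cC)}w_\cC^2 .
\end{equation}

\paragraph{Counting the clusters.}
By (\ref{coef}), and up to the factor $C^{|\alpha_\cC|+1}$, the term $K^{\varphi(\cC)}w_\cC^2$ is bounded by a product of the following weights: $a^2$ per site, $K^{-2}$ per edge, $y^2/K$ per leg, $\eps^2$ per unmarked arc, $\eps^2$ per marked block, and $\eps^4/K$ per free mark. A star with at most three legs, at most two marks and no free mark has the additional weight $\eps^4$.

We explore a cluster as follows, starting with the root component. Within a component, visit the sites in order of discovery, and list their remaining arcs and free marks one at a time. Between components, visit the marked blocks in order of discovery. At each block, start in turn every unexplored component that marks it, beginning with a mark over that block.

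Record the kind of each step, and record when the exploration moves to the next site or block. For clusters with $d$ arcs, there are at most $C^{d+1}$ such records. Together with the groups, sites and blocks chosen at each step, the record determines the cluster, up to the labels of repeated arcs and the powers of the free marks. These account for at most another factor $C^d$.

Put $\kappa=\beta^7$. Multiply the weight by $\kappa$ whenever a marked arc or the marked root edge discovers a block, and by $\kappa^{-1}$ whenever a mark lies over a block that has already been discovered. If $w_\cC\ne0$, then a block discovered in the first way carries a second mark, because $\E\bx=0$. The new factors thus have product at least one, and the modified weight is still an upper bound.

A cluster has at most $3D$ marked blocks and at most $4D$ sites. Choosing a new site in a given group contributes $a^2m\le Cy^2K$. We charge the weight $\eps^2$ of a block to the step that discovers it. Using (\ref{par}), the total weight of all choices at one step is bounded, up to a constant, as follows.
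\begin{enumerate}
\item[(a)] A leg, or an edge to a new site, that is unmarked or marks a new block has weight $K(y^2/K)\eps^2=\beta^{16}$. There is a further factor $\kappa$ if it is marked.
\item[(b)] A leg, or an edge to a new site, that marks an old block has weight $D(y^2/K)/\kappa\le\beta^{45}$.
\item[(c)] An edge to an old site has weight $DK^{-2}/\kappa\le\beta^{45}$.
\item[(d)] A free mark that does not start its component has weight $K(\eps^4/K)/\kappa=\beta^{61}$.
\item[(e)] The first step of a non-root component has weight $y^4/\kappa=\beta^{-43}$ if it is a leg or an edge, and $y^2\eps^4/\kappa=\beta^{43}$ if it is a free mark.
\end{enumerate}

We check that a non-root component with $e$ arcs contributes at most $(C\beta)^e$. This is clear if it starts with a free mark. Otherwise it contributes at most $C^e\beta^{-43+16(e-1)}$, which suffices for $e\ge4$. Now let $e\le3$. If there is a step of kind (b) or (c), the bound improves to $C\beta^{2+16(e-2)}$ with $e\ge2$, which suffices. A step of kind (d) gives a further factor $\beta^{61}$, which also suffices. If there is no step of these kinds, the component is a tree, and hence a star because the other small trees were omitted. If it has at most two marks, it carries the factor $\eps^4=\beta^{68}$. If it has three marks, it contributes $C\beta^{-43}(\beta^{16}\kappa)^2=C\beta^3$.

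The root component with $e$ arcs contributes at most $Ca^4(C\beta)^e$, where $a^4$ is the weight of the two fixed sites. The right side of (\ref{sum}) is therefore at most $Ca^4\sum_{d\ge0}(C\beta)^d\le Ca^4$. \qed

\subsection{Proof of Corollary \ref{sst}}

Ordering the rows by increasing strength and the columns by decreasing strength shows that a strongly stochastically transitive matrix belongs to $\cM_{n,n}$. So Theorem~\ref{upper} applies.

For the lower bound, divide the players into a strong half and a weak half. Let the winning probabilities be $1/2$ within each half. Let the probabilities that strong players beat weak players be given by (\ref{prior}), with one extra column equal to $3/4$ if $n$ is odd. These entries are at least $1/2$, so the resulting matrix is strongly stochastically transitive. The Poisson means are at least $1/4$ and are affine in $S$, with a linear part of norm at most $\surd12<4$. Hence (\ref{fock}) and the rest of the proof are unchanged, and it remains to take $\delta$ small. \qed

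\section{Proofs of Technical Results}\label{technical}

\subsection{Steps in a Monotone Block: Proof of Lemma \ref{step}}

For a block $B$ with $m$ rows and $m'$ columns, put $G(x,y)=B_{\lceil xm\rceil,\lceil ym'\rceil}$ on $(0,1]^2$ and $z=G(1/2,1/2)$. The corresponding central value of the reflected block is $1-z'$ for some $z'\ge z$. Since $\int(G-z)_+^2+\int(z'-G)_+^2\ge v$, we may assume after a reflection that $\int(G-z)_+^2\ge v/2$.

Call a dyadic triple $(a,b_0,h_0)\in(0,1]^3$ \emph{admissible} if $G\ge z+h_0$ on $(1-a,1]\times(1-b_0,1]$. A dyadic decomposition of the values gives a level $h_0$ for which the set $\{G\ge z+h_0\}$ has area at least $cv/(Lh_0^2)$. Cut this set into the $O(L)$ strips $1-2a<x\le1-a$ with dyadic $a$, together with a last strip contained in the top row. The set is increasing, so the area of each strip is at most twice that of an admissible rectangle at level $h_0$. Hence some admissible triple has $ab_0h_0^2\ge cv/L^2$.

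Choose an admissible triple that maximizes $ab_0h_0^2$, and transpose if necessary so that $a\le b_0$. Then $a\le1/2$, since the rectangle cannot contain the centre.

If $G(1/4,1-b_0/2)\le z+h_0/2$, the block has an $(a,I,h_0/2)$-step with $I=(1-b_0,1-b_0/2]$, as required. Otherwise $G>z+h_0/2$ on $[1/4,1]\times[1-b_0/2,1]$. Then $(1/2,b_0/2,h_0/2)$ is admissible, and maximality gives $b_0\ge a\ge1/16$. For $x\in(1/4,1/2]$, we now have $G(x,y)>z+h_0/2$ when $y>31/32$, and $G(x,y)\le z$ when $y\le1/4$. The transposed block thus has a $(1/32,(1/4,1/2],h_0/2)$-step, which is also as required. \qed

\subsection{Decay of Singular Values: Proof of Lemma \ref{decay}}

Let $A_1\le\dots\le A_m$ be the rows of $\bar A$. Divide them into $J\le\log_2(2m)$ nonempty shells, where shell $j$ consists of the rows with $2^j\le\min(i,m+1-i)<2^{j+1}$. Put $d_j=A_{m+1-2^j}-A_{2^j}$. Pairing the bottom $2^j$ rows with the top $2^j$ rows gives $2^j\|d_j\|^2\le2\|\bar A\|_F^2$.

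For an integer $r\ge1$, cut shell $j$ into at most $r$ consecutive pieces of size at most $\lceil2^{j+1}/r\rceil$, and replace each row by the first row of its piece. The ranges of the pieces are nonnegative vectors whose sum is at most $d_j$, so their squared norms sum to at most $\|d_j\|^2$. The squared error in the shell is thus at most $2^{j+1}\|d_j\|^2/r\le4\|\bar A\|_F^2/r$.

We have obtained an approximation of rank at most $rJ$ with squared error at most $4J\|\bar A\|_F^2/r$. Hence $\sigma_{2rJ}^2(\bar A)\le4\|\bar A\|_F^2/r^2$. Take $r=\lfloor k/(2J)\rfloor$. If this is zero, the claim is trivial. \qed

\subsection{Monotonicity of the Prior: Proof of Lemma \ref{mono}}

We first bound the coefficients. We have $c_l^2\le Ca\eps^{-2}$, so $|c_l|\le C\eps^{12}$ by (\ref{par}), and $|\theta_l|\le C\vartheta$. Replacing $\theta_l$ by $(l+1)\vartheta$ changes its $q$th power by at most $C^q|c_l|\vartheta^q/\eps$. The sum $\sum_lg_l\{(l+1)\vartheta\}^q$ vanishes for $q<J$. For $q\ge J$, it is at most $C^q\eps\theta^q\surd a$ in absolute value, by (\ref{par}). Therefore
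\begin{align}
\Big|\sum_lg_l\theta_l^q\Big|&\le C^{q+1}\surd a\,\big(\eps^{-2}\vartheta^q+1\{q\ge J\}\,\eps\theta^q\big),\label{twin}\\
|M_{t,q}|&\le C^{q+1}a\,(\theta^q+\eps^{-3}\vartheta^q)\qquad(t=1,2).\label{M}
\end{align}
For $q\le2$, (\ref{M}) is at most $Ca\eps^{-3}\vartheta^q$. After rescaling by $\vartheta$, the systems (\ref{match}) have fixed nodes. Together with (\ref{par}), this gives
\begin{equation}\label{size}
|s_l|+|v_l|\le Ca\eps^{-3},\qquad|d_l|\le CaK\eps^{-10},\qquad s_l^2+d_l^2\le a\eps^2,\qquad2y|d_l|\le\rho'/K .
\end{equation}

The last two terms of (\ref{prior}) sum to at most $2h$ in absolute value. So the entries lie in $[1/2,3/4]$, and they increase from one group to the next. Within a group, order the rows by type and subtype. Fix a column $j$ in group $Q$ and consider the changes in $n^{1/2}\Theta_{ij}$.

Between consecutive types below the top, $R_Q$ increases by $\vartheta(1+o(1))$. The term containing $g_ig_j$ changes by at most $2y/\Lambda^2=2\vartheta/9$, and the term containing $u_iu_j$ decreases by at most $ya'=o(\vartheta)$. Between consecutive subtypes of a sweep, only $R_Q$ changes, and it increases by at least $\rho'/K-2y|d_l|\ge0$. On entering the top type, $R_Q$ increases by at least $y\xi_{PQ}$, while the last term of (\ref{prior}) decreases by at most $n^{1/2}ha'\xi_{PQ}=y\xi_{PQ}$. In every case the net change is nonnegative. The same argument applies to the columns. \qed

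\subsection{Moments of a Site: Proof of Lemma \ref{moments}}

For (i), we have $\E_0u=a-\pi a'=0$. Since $\sum_lg_l=\sum_lg_l(l+1)=0$, we also have $\E_0g=0$, and both $\E_0(uR)$ and $\E_0(gR)$ equal $a\{(\theta_*+\vartheta)\one+w\}$.

For the remaining parts, expand each $R_{k_s}$ into its deterministic part and its multiple of $w_{k_s}$. Let $A$ be the set of indices at which the second part is taken, and put $q=r-|A|$.

For (ii), only the top, bottom and twin types matter, and $|u|,|g|\le1$. The top type contributes at most $ay^{|A|}\theta_*^q\le C^rb_A^*$. The bottom type contributes only when $A=\emptyset$, and then at most $\pi a'\vartheta^r$. The twins contribute only if $\phi=g^d$. When $d+|A|\ge2$, their contribution is at most $C^{r+1}b_A^*$, because $g^2$ and $|gc_l|$ are both at most $Ca$. When $d=1$ and $A=\emptyset$, their contribution is $\pi a^{1/2}\Lambda^{-1}\sum_lg_l\theta_l^r$. This is zero for $r=0$, and at most $C^{r+1}a\theta^r$ for $r\ge1$ by (\ref{twin}).

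For (iii), let $A\ne\emptyset$. The top, twin and shift types together contribute
\begin{equation}\label{plain}
y^{|A|}\bx^A\Big(a\theta_*^q+\pi\sum_lc_l^{|A|}\theta_l^q+\pi\sum_ls_l^{|A|}x_l^q\Big).
\end{equation}
Sweep $l$ contributes
\begin{equation}\label{sweep}
y^{|A|}\bx^A\,\frac{\pi}{2K}\sum_{k=1}^K(d_l\bx_k)^{|A|}\Big\{\prod_{s\notin A}(z^+_{l,k})_{k_s}+(-1)^{|A|}\prod_{s\notin A}(z^-_{l,k})_{k_s}\Big\}.
\end{equation}
If $|A|\ge2$, we assign (\ref{sweep}) to the coefficients $b_{A,k,|A|}$. They are at most $C^r\eps^2b_A^*$, since $d_l^2\le a\eps^2$.

If $A=\{s\}$, we telescope the difference in (\ref{sweep}). This gives one term for each $s'\ne s$, equal to $\rho1\{k_{s'}=k\}+\rho'/K$ times a product of $r-2$ factors, each within $2\rho$ of $x_l'$. Recall that $\pi d_l/K=v_ly/\rho$. We assign the parts containing $\rho'/K$ to $b_{A,k,1}$, and they are at most
\[
C^r|v_l|\,y^2(\rho'/\rho)\,\vartheta^{r-2}\le C^r\eps^2\,ay\theta^{r-1}=C^r\eps^2b_A^* .
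\]
The parts containing $\rho$ are multiples of $\bx_{k_s}\bx_{k_{s'}}$, and we assign them to $b_{\{s,s'\}}$. Each unordered pair arises twice, each time with the factor $y^2v_l/2$. Sweep $l$ therefore adds $y^2v_l(x_l')^{r-2}$ to $b_{\{s,s'\}}$, with an error of at most
\[
C^ry^2|v_l|\rho\,\vartheta^{r-3}\le C^r\eps^2b^*_{\{s,s'\}},
\]
where we used $\theta\ge\eps$. The error is zero when $r=2$.

Combining this with (\ref{plain}) and (\ref{size}), we obtain
\begin{align*}
b_A&=y\Big(M_{1,q}+\pi\sum_ls_lx_l^q\Big)&&\text{if }|A|=1,\\
b_A&=y^2\Big(M_{2,q}+\sum_lv_l(x_l')^q\Big)+O(C^r\eps^2b_A^*)&&\text{if }|A|=2 .
\end{align*}
For $q\le2$, the brackets vanish by (\ref{match}), and this covers all cases with $r\le3$. For $q\ge3$, they are at most $C^qa\theta^q$ by (\ref{M}) and (\ref{size}), since $\eps^{-3}\vartheta^q\le\theta^q$. Finally, if $|A|\ge3$, then $b_A$ is the coefficient in (\ref{plain}). It is at most $C^rb_A^*$, because $|c_l|^3+|s_l|^3\le a$. \qed

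\end{document}
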